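\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[headings]{fullpage}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\Qpbar}{\overline{\mathbf{Q}}_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\kk}{\mathbf{k}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
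\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\gr}{gr}

\title{Sen theory and the local Langlands correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K_\infty/K$ be a $p$-adic Lie extension of a $p$-adic field, with Sen operator $\Theta$. We show that $\Theta$ computes the classical local Langlands correspondence for the complex representations of $\Gal(K_\infty/K)$. If such a representation has coadjoint orbit $\xi$, the Bushnell--Kutzko element of the associated supercuspidal representation of $\GL_n(K)$ is asymptotic to the Hodge--Tate period $\xi(\Theta)$. When the Galois group is pro-$p$, we determine the strata of this supercuspidal representation down to a level that does not depend on $n$ or on the conductor. We also obtain an explicit reciprocity law in the layers of $K_\infty/K$, and we show that only finitely many root numbers occur when the Lie algebra is semisimple.
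\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Sen operator of a $p$-adic Lie extension}
Let $K\subset\Qpbar$ be a finite extension of $\Qp$, and let $v$ be the valuation of $\Cp$ with $v(p)=1$. We fix a continuous representation $\rho:G_K\to\GL_N(\Zp)$, with image $\Gamma$. Let $K_\infty$ and $K_j$ be the fields cut out by $\rho$ and by $\rho \bmod p^j$. Every $p$-adic Lie extension of $K$ is such a $K_\infty$. We write $I$ for the inertia subgroup of $\Gamma$ and $\ii$ for its Lie algebra, and \emph{we assume throughout that $I$ is infinite}.

Let $\Theta\in\Mat_N(\Cp)$ be the Sen operator of $\rho$, normalized so that the cyclotomic character $\cyc$ has operator $1$. The following is proved in \cite[\S3.2]{Sen80}.

\begin{theo}[Sen]\label{sen}
We have $\Theta\in\Cp\otimes_{\Qp}\ii$, and $\xi\mapsto\xi(\Theta)$ is an injective $\Gamma$-equivariant map from the dual $\ii^*$ to $\hat K_\infty$.
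\end{theo}

\begin{rema}
(i) The periods $\xi(\Theta)$ belong to the field $\hat K_\infty^{\mathrm{la}}$ of locally analytic vectors, over which Berger and Colmez \cite{BC} extended Sen theory to $\Gamma$ of any dimension. If $\Gamma$ is open in $\SL_2(\Zp)$ and $\Theta$ is not nilpotent, two of these periods serve as coordinates on that field \cite[\S5]{BC}.

(ii) This theory has since been carried over to completed cohomology \cite{Pan}, to de Rham periods \cite{GPP} and to prismatization \cite{ALRS}, always with $p$-adic coefficients.
\end{rema}

One motivation of \cite{BC} is non-commutative Iwasawa theory. There the part of Dirichlet characters is played by the Artin representations of $\Gamma$, that is, its continuous finite-dimensional complex representations. For the cyclotomic tower, or a Lubin--Tate tower, their automorphic counterparts are known explicitly from local class field theory. The goal of this article is to describe these counterparts for an arbitrary tower, by means of the periods $\xi(\Theta)$.

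In what follows, $c$ and $O(1)$ denote constants that depend only on $\rho$ and on choices fixed once and for all.

\subsection{The reciprocity map}
Let $\rec_L:L^\times\to G_L^{\mathrm{ab}}$ be the reciprocity map that sends uniformizers to geometric Frobenius elements. By the Ax--Sen--Tate theorem, we can choose $\Theta_j\in\Mat_N(K_j)$ with $v(\Theta-\Theta_j)\geq j+v(\Theta)-2$. The extension $K_{2j}/K_j$ is abelian, and our first result (\S\ref{recsec}) gives its Artin symbol.

\begin{theo}\label{thA}
There is a constant $c$ such that, if $j\geq c$ and if $y\in K_j$ satisfies $v(y)\geq c$, then
\[ \rho\big(\rec_{K_j}(\exp y)\big)\equiv 1+\Tr_{K_j/\Qp}(y\,\Theta_j) \pmod{p^{2j}}. \]
\end{theo}

This formula has the shape of the explicit reciprocity laws of Artin--Hasse, Iwasawa \cite{Iw}, Wiles \cite{Wi} and Sen \cite{SenR}, which concern Kummer theory for the multiplicative group or for a Lubin--Tate group. The idea of deriving such a law from the Galois cohomology of $\Cp$ is Sen's.

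\subsection{Supercuspidal representations}\label{introLL}
Fix a character $\psi:\Qp\to\mathbf{C}^\times$ with kernel $p\Zp$, and put $\psi_L=\psi\circ\Tr_{L/\Qp}$. Let $\sigma$ be an irreducible Artin representation of $\Gamma$, of dimension $n$. Let $\pi(\sigma)$ be the supercuspidal representation of $\GL_n(K)$ attached to it by the local Langlands correspondence \cite{HT,He}. Each of $\sigma$ and $\pi(\sigma)$ has a description in terms of a Lie algebra.

\quad$\bullet$ Put $\ii_j=\ii\cap p^j\Mat_N(\Zp)$ and fix a large integer $j_0$. The function $X\mapsto\tr\sigma(\exp X)$ on $\ii_{j_0}$ is a linear combination of characters $\psi\circ\xi$ with $\xi\in\ii^*$. We call the $\xi$ that occur the \emph{parameters} of $\sigma$. By the orbit method \cite{Ho,BS}, they form one $\Gamma$-orbit modulo a fixed lattice, and every $\xi$ is a parameter of some $\sigma$.

\quad$\bullet$ The representation $\pi(\sigma)$ is built from a simple stratum $[\mathfrak A,\ell,0,\beta]$, where $\beta\in\Mat_n(K)$ generates a field \cite{BK}. We scale $\beta$ so that the corresponding character is $1+X\mapsto\psi_K(\tr\beta X)$, and call it a \emph{Bushnell--Kutzko element} of $\pi(\sigma)$. In depth zero we take $\beta=0$.

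Our main result is that the map $\xi\mapsto\beta$ is the Sen operator. For $\xi\in\ii^*$, put
\[ m(\xi)=\max\big(0,-v(\xi(\Theta))\big),\qquad h(\xi)=\max\Big(0,-\min_{X,Y\in\ii_0}v(\xi([X,Y]))\Big). \]
We have $h(\xi)\leq m(\xi)+O(1)$, and $h(\xi)=m(\xi)+O(1)$ if $\ii$ is semisimple. The following is proved in \S\ref{locsec}.

\begin{theo}\label{thB}
There is a constant $c$ with the following property. If $\sigma$ has parameter $\xi$, then every Bushnell--Kutzko element $\beta$ of $\pi(\sigma)$ satisfies
\[ v\big(\beta-\xi(\Theta)\big)\geq-\tfrac56\,m(\xi)-c \]
for a suitable $K$-embedding of $K[\beta]$ in $\Cp$.
\end{theo}

\begin{coro}
Let $\sigma_k$ have parameter $p^{-k}\xi$, and let $\beta_k$ be a Bushnell--Kutzko element of $\pi(\sigma_k)$. For suitable embeddings, $p^k\beta_k\to\xi(\Theta)$ in $\Cp$ as $k\to+\infty$.
\end{coro}

The proof of Theorem \ref{thB} only uses congruence subgroups whose level is half the depth of $\pi(\sigma)$. We can in fact reach a fixed level. A norm on $K^n$ defines a filtration $A^r=\{X: v(X)\geq r\}$ of $\Mat_n(K)$. We say that $\pi$ \emph{contains the stratum} $(\beta,r)$, where $\beta\in\Mat_n(K)$ and $r\geq4$, if
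\begin{equation}\label{contains}
\tr\int_{A^r}\psi_K(-\tr\beta X)\,\pi(\exp X)\,dX\neq0 .
\end{equation}
In other words, $\beta$ is a parameter of the restriction of $\pi$ to $1+A^r$. The stratum is \emph{pure} if $K[\beta]$ is a field and the norm is a $K[\beta]$-norm. The next theorem (\S\ref{mainsec}) says which pure strata occur in $\pi(\sigma)$. The inequalities again refer to a suitable embedding of $K[\beta]$.

\begin{theo}\label{thC}
Assume that $\Gamma$ is a pro-$p$ group. The following holds for every irreducible $\sigma$, with parameter $\xi$ and dimension $n$.

{\rm (i)} Given $c_0$, there is $r$, depending only on $\rho$ and $c_0$, such that $\pi(\sigma)$ contains every pure stratum $(\beta,r)$ on $K^n$ with
\[ v\big(\beta-\xi(\Theta)\big)\geq-\tfrac12h(\xi)-c_0 . \]
If $c_0$ exceeds a constant depending only on $\rho$, such strata exist, with $\beta\in K_\infty$.

{\rm (ii)} Conversely, every pure stratum $(\beta,r)$ contained in $\pi(\sigma)$ satisfies
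\[ v\big(\beta-\xi(\Theta)\big)\geq-\max\big(r,\tfrac12(h(\xi)+r)\big)-O(1). \]
\end{theo}

\begin{rema}
(i) The group $\Gamma$ becomes pro-$p$ after a finite extension of $K$ of degree prime to $p$. This changes neither $\Theta$ nor the wild inertia group.

(ii) The exponent $h(\xi)/2$ cannot be improved. If $\Gamma$ is open in $\SL_2(\Zp)$, then $n=p^{h(\xi)+O(1)}$. For $t\leq h(\xi)$, the orbit of $\xi(\Theta)$ meets $p^{2(h(\xi)-t)+O(1)}$ discs of radius $p^t$. So an element of degree at most $n$ can lie in one of them only if $t\geq h(\xi)/2-O(1)$.

(iii) We do not determine $\pi(\sigma)$ completely, since the theorem gives no information below level $r$. The point is that $r$ stays fixed while the depth and the dimension grow.

(iv) The correspondence is explicit in the essentially tame case (\cite{BH05} and its sequels). For totally wild representations there are explicit results in prime dimension \cite{Ku,Mo}, for epipelagic representations \cite{BH14}, and for those of Carayol type \cite{BH19}. In general, Bushnell and Henniart \cite{BH17} match the ramification filtration with the filtration of simple characters, which compares distances on the two sides. If $\Gamma=I$ is pro-$p$ and $\ii$ is not abelian, our representations are totally wild and have unbounded dimension. We know of no earlier formula for their strata.
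\end{rema}

\subsection{Root numbers}
Let $W(\sigma)=\varepsilon(\frac12,\sigma,\psi_K)$. In the cyclotomic tower these numbers are normalized Gauss sums, and they take infinitely many values. The situation changes at the other extreme (\S\ref{rootsec}).

\begin{theo}\label{thD}
If the Lie algebra of $\Gamma$ is perfect, for instance semisimple, then $W(\sigma)$ takes only finitely many values as $\sigma$ runs through the irreducible Artin representations of $\Gamma$.
\end{theo}

\section{Reminders and complements}

Unless stated otherwise, fields are finite extensions of $\Qp$ inside $\Qpbar$. We put
\[ D(x,t)=\{z\in\Cp: v(z-x)\geq-t\}. \]
We use the Ax--Sen--Tate theorem in the following form \cite{Ax}: if $G_L$ stabilizes $D(x,t)$, then $L$ meets $D(x,t+2)$. It also holds for the completion $\breve L$ of the maximal unramified extension of $L$, whose Galois group is the inertia group $I_L$.

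\subsection{Ramification}
Let $\GG^t=G_{\Qp}^t$ be the ramification filtration in the upper numbering. If $L$ has absolute ramification index $e_L$ and absolute different $\mathfrak d_L$, put
\[ \delta_L=v(\mathfrak d_L)-1+1/e_L . \]

\begin{lemm}\label{ram}
{\rm (i)} If $t>\delta_L+1$, then $\GG^t=G_L^{e_L(t-\delta_L)}$.

{\rm (ii)} If $\GG^t\subset G_L$, then $\delta_L\leq t$.

{\rm (iii)} If $F\subset L$, the minimum of $v(\Tr_{L/F}y)-v(y)$ on $L^\times$ is $\delta_L-\delta_F$. The same holds for $\breve L/\breve F$.
\end{lemm}

\begin{proof}
Put $e=e_L$. Let $\varpi$ be a uniformizer of $L$, with Eisenstein polynomial $\sum a_iT^i$ over the maximal unramified subfield. If $y\varpi$ is another root, then $\sum_{i=1}^ea_i\varpi^i(y^i-1)=0$. If we had $v(y-1)>1$, then $v(y^i-1)=v(i)+v(y-1)$, and the nonzero terms of this sum would have distinct valuations. Hence the numbers $i_y=e\,v(y-1)$ are at most $e$. Their sum is $e\delta_L$.

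The Herbrand function of $L/\Qp$ is $\varphi(u)=\frac1e\big(u+\sum_y\min(u,i_y)\big)$. We have $\GG^{\varphi(u)}\cap G_L=G_L^u$, and $\GG^{\varphi(u)}\subset G_L$ if and only if $u$ exceeds all the $i_y$ \cite[Appendix]{De}. In that range $\varphi(u)=u/e+\delta_L$, which gives (i) and (ii). Point (iii) follows from the formula $\Tr_{L/F}(\mm_L^i)=\mm_F^{\lfloor(i+d)/e(L/F)\rfloor}$, where $\mm_L^d$ is the different of $L/F$.
\end{proof}

In particular, passing to a Galois closure or to a compositum increases the largest $\delta$ by at most $1$. Moreover, for $t>\delta_L+1$, the image of $\GG^t$ in $G_L^{\mathrm{ab}}$ consists of the elements $\rec_L(\exp y)$ with $v(y)\geq t-\delta_L$.

Norms on vector spaces are written additively and denoted by $v$. Over our fields, every finite-dimensional normed space has an orthogonal basis, which can be chosen adapted to a given flag.

\begin{lemm}\label{tensor}
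Let $M/F$ be finite and let $F\subset L\subset\Qpbar$, with $L$ possibly of infinite degree. For $z\in L\otimes_FM$, let $v(z)$ be the tensor product norm, and let $v_{\mathrm{sp}}(z)$ be the least valuation of an image of $z$ in $\Qpbar$. Then $v_{\mathrm{sp}}(z)-(\delta_M-\delta_F)\leq v(z)\leq v_{\mathrm{sp}}(z)$.
\end{lemm}

\begin{proof}
Let $(e_i)$ be an orthogonal basis of $M/F$, and let $(e_i^*)$ be its dual for the trace. By Lemma \ref{ram}(iii),
\begin{equation}\label{dual}
v(e_i)+v(e_i^*)=-(\delta_M-\delta_F).
\end{equation}
We have $z=\sum z_i\otimes e_i$ with $z_i=\Tr(z\cdot(1\otimes e_i^*))$, so $v(z_i)\geq v_{\mathrm{sp}}(z)+v(e_i^*)$. The other inequality is clear.
\end{proof}

\subsection{The orbit method}
Let $\mathfrak u$ be a Lie algebra, free of finite rank over $\Zp$, with $[\mathfrak u,\mathfrak u]\subset p^3\mathfrak u$. Let $U=\exp\mathfrak u$. For $U$-invariant functions supported in $p\mathfrak u$, the exponential identifies convolution on $\mathfrak u$ with convolution on $U$. This is proved in \cite[\S2]{BS}, which includes $p=2$. It has the following consequence.

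\begin{lemm}\label{orbit}
Let $\mathfrak a\subset p\mathfrak u$ be a $U$-stable lattice. For a $U$-orbit $\Omega$ of characters of $\mathfrak a$, let $\ee_\Omega$ be the image under $\exp$ of the measure $\sum_{\lambda\in\Omega}\lambda^{-1}(X)\,dX$, where $dX$ has mass $1$. The $\ee_\Omega$ are orthogonal central idempotents of the Hecke algebra of $U$, and their sum acts by $1$ on smooth representations. If $W$ is an admissible representation and $\lambda\in\Omega$, then
\[ \tr\Big(\int_{\mathfrak a}\lambda^{-1}(X)\exp(X)\,dX\ \Big|\ W\Big)=\frac{\dim\ee_\Omega W}{|\Omega|}\geq0 . \]
\end{lemm}

We call these traces the Fourier coefficients of $W$ on $\mathfrak a$. A Fourier coefficient on a sublattice of $\mathfrak a$ is the sum of those above it, so no cancellation can occur.

\subsection{Strata}
Let $V$ be a normed $F$-vector space, and give $A=\End_F(V)$ the operator norm. Put
\[ A^r=\{X: v(X)\geq r\},\qquad U^r=1+A^r,\qquad \Lambda^r=\{X: v(X)>-r-\delta_F\}. \]
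The largest ideal on which $\psi_F$ is trivial is $\{v>-\delta_F\}$. Hence $\Lambda^r$ is the orthogonal of $A^r$ for the pairing $\psi_F(\tr XY)$.

To a stratum $(\beta,r)$, with $r\geq4$, we attach the set
\[ \NN(\beta)=\Ad(U^3)\beta+\Lambda^r . \]
It defines an idempotent $\ee(\beta)$ by Lemma \ref{orbit}, with $\mathfrak u=A^3$ and $\mathfrak a=A^r$. A representation $\pi$ contains $(\beta,r)$, in the sense of \eqref{contains}, if and only if $\pi(\ee(\beta))\neq0$. Positivity of the Fourier coefficients gives the next lemma.

\begin{lemm}\label{mono}
Let $(\beta,r)$ and $(\beta',r')$ be strata for two norms on $V$, with $A'^{r'}\subset A^r$ and $\beta-\beta'\in\Lambda'^{r'}$. If $\pi$ contains the first, it contains the second.
\end{lemm}

\begin{lemm}\label{inter}
If an irreducible $\pi$ contains strata $(\beta,r)$ and $(\beta',r')$, for two norms on $V$, then $\beta+\Lambda^r$ meets a conjugate of $\beta'+\Lambda'^{r'}$.
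\end{lemm}

\begin{proof}
After conjugating the second stratum, we may assume that $\pi(\ee(\beta))\pi(\ee(\beta'))\neq0$. The images of the two idempotents then have a common constituent as representations of $\exp(A^3\cap A'^3)$. By Lemma \ref{orbit}, they have nonzero Fourier coefficients at a common character of $A^r\cap A'^{r'}$. So $\NN(\beta)-\NN(\beta')$ meets $\Lambda^r+\Lambda'^{r'}$, and therefore $\NN(\beta)$ meets $\NN(\beta')$.
\end{proof}

The eigenvalues of a large matrix can move a long way under a small perturbation. For pure elements we have the following bound, which does not involve $\dim V$.

\begin{lemm}\label{spec}
Let $\beta\in A$ be pure. Let $M/F$ be Galois, put $\Delta=\delta_M-\delta_F$, and let $\BB\subset M$ be finite and stable under $G_F$. Put $\DD=\bigcup_{b\in\BB}D(b,t)$. Let $T\in\End(V\otimes_F\Qpbar)$ satisfy $v(T)>\Delta-t$. If the eigenvalues of $\beta$ lie in $\DD$, so do all those of $\beta+T$. Otherwise, no eigenvalue of $\beta+T$ lies in $\DD$.
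\end{lemm}

\begin{proof}
Take $a\in\Qpbar$, outside $\DD$ in the first case and inside $\DD$ in the second. It suffices to show that $v((\beta-a)^{-1})\geq t-\Delta$.

In the first case, choose orthogonal idempotents $\epsilon_b\in F[\beta]\otimes_FM$, with sum $1$, such that $v_{\mathrm{sp}}(\epsilon_b(\beta-b))\geq-t$. In the second case, choose $b$ with $a\in D(b,t)$, and note that $v_{\mathrm{sp}}((\beta-b)^{-1})>t$. Then $(\beta-a)^{-1}$ is respectively
\[ -\sum_b\sum_{i\geq0}\epsilon_b(\beta-b)^i(a-b)^{-i-1}\qquad\text{or}\qquad\sum_{i\geq0}(a-b)^i(\beta-b)^{-i-1}. \]
By purity, the operator valuation of an element of $F[\beta]\otimes_FM$ is at least its tensor valuation. Lemma \ref{tensor}, applied to each term, gives both the convergence and the bound.
\end{proof}

We call $(\beta,r)$ \emph{abelian} if $v(\beta)+2r>3-\delta_F$. In that case
\[ \lambda_\beta(g)=\psi_F(\tr\beta(g-1))=\psi_F(\tr\beta\log g) \]
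is a character of $U^{r-1}$, and $\pi$ contains $(\beta,r)$ if and only if $\pi|_{U^r}$ contains $\lambda_\beta$.

If $\sigma$ is an Artin representation of $G_F$, then $\pi(\sigma)$ is tempered. The correspondence respects twists, and it takes direct sums to parabolic induction. For cyclic extensions, it takes restriction to base change and induction to automorphic induction (\cite[Lemma VII.2.6]{HT}, \cite{He}).

\begin{lemm}\label{depth}
Let $\sigma$ be irreducible and trivial on $\GG^t$, with $t>\delta_F+1$. Put $d=t-\delta_F$.

{\rm (i)} For a suitable norm, $\pi(\sigma)$ has a nonzero vector fixed by $U^d$.

{\rm (ii)} If $\beta$ is a Bushnell--Kutzko element of $\pi(\sigma)$ and $r\geq d/2+4$, then $\pi(\sigma)$ contains a pure abelian stratum $(\beta,r)$.
\end{lemm}

\begin{proof}
This is clear in depth zero. Otherwise let $[\mathfrak A,\ell,0,\beta]$ be the simple stratum. The lattice chain of $\mathfrak A$ defines an $F[\beta]$-norm. Put $d_0=\ell/(e(\mathfrak A)e_F)$, so that $v(\beta)=-d_0-\delta_F$. The correspondence preserves conductors, so the conductor formula of \cite{Bu} shows that the break of $\sigma$ is $e_Fd_0$. Hence $d_0<d$. Finally, a simple character attached to the stratum is equal to $\psi_F(\tr\beta X)$ at $1+X$ when $v(X)>d_0/2$, and it is trivial when $v(X)>d_0$ \cite[\S3.2]{BK}.
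\end{proof}

\section{The Sen operator and the reciprocity map}

In this section, we compute the restriction of $\sigma$ to the higher ramification groups in terms of $\xi(\Theta)$.

For real $t$, let $I_t$ be the set of $g\in I$ with $v(g-1)\geq t$. We take $j_0\geq4$ such that $I_j=\exp\ii_j$ for all integers $j\geq j_0-1$. By Sen's filtration theorem \cite{Sen72} and Lemma \ref{ram}, there is $c$ such that
\begin{equation}\label{filt}
I_{t+c}\subset\rho(\GG^t)\subset I_{t-c}\qquad(t>\delta_K+1).
\end{equation}
By Lemma \ref{ram} again, $\delta_{K_j}=j+O(1)$. We give $\ii^*$ the norm dual to the lattice $\ii_0$. Theorem \ref{sen} implies that $v(\xi(\Theta))=v(\xi)+O(1)$.

\subsection{Characters and coboundaries}
The first lemma is a quantitative form of Tate's computation of $H^1(I_L,\Cp)$ \cite{Ta}. What matters is that it is uniform in $L$.

\begin{lemm}\label{cobound}
Let $\eta:I_L\to\Qp/p\Zp$ be a continuous character. Suppose that there is $z\in\Cp$ with $v(\eta(g)-(g-1)z)\geq0$ for all $g\in I_L$. Then $\eta$ is trivial on $\GG^t$ for $t>\delta_L+4$.
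\end{lemm}

\begin{proof}
Write $\ker\eta=I_M$ with $M/L$ finite. Then $\breve M/\breve L$ is cyclic of some degree $p^k$, with a generator $\gamma$ such that $\eta(\gamma)=p^{1-k}$. By Ax--Sen--Tate, there is $y\in\breve M$ with $v(z-y)\geq-2$. The element $p^{1-k}-(\gamma-1)y$ has valuation at least $-2$, and its trace to $\breve L$ is $p$. Lemma \ref{ram}(iii) gives $\delta_M\leq\delta_L+3$, and we conclude by Lemma \ref{ram}(i).
\end{proof}

For $b\in L$, let $\eta_b:G_L\to\Qp$ be the homomorphism defined by
\[ \eta_b(\rec_Lu)=\Tr_{L/\Qp}(b\log u),\qquad\text{where }\log p=0, \]
and put $\chi_b=\psi\circ\eta_b$. These definitions are compatible with enlarging $L$. If $t>\delta_L+1$ and $t>-v(b)$, then $\chi_b$ is trivial on $\GG^t$.

\begin{lemm}\label{etab}
The cocycle $\eta_b-b\log\cyc:I_L\to\Cp$ is a coboundary.
\end{lemm}

\begin{proof}
Restriction to an open subgroup is injective on $H^1(I_L,\Cp)$, so we may assume that $L/\Qp$ is Galois. Let $\chi_L$ be a Lubin--Tate character. On $I_L$, our cocycle is $\sum_{\tau\neq\mathrm{Id}}(\tau(b)-b)\log\tau\chi_L$. For $\tau\neq\mathrm{Id}$, the function $\log\tau\chi_L$ is the coboundary of the period $x_\tau$ of \cite[\S4.2]{BC}.
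\end{proof}

\begin{lemm}\label{period}
For large $j$, there is $Z\in\Mat_N(\Cp)$ such that every $g$ fixing $K_j(\mu_{p^j})$ satisfies
\[ v\big(\log\rho(g)-\Theta\log\cyc(g)-(g-1)Z\big)\geq2j-O(1). \]
\end{lemm}

\begin{proof}
Let $P\in\GL_N(\Cp)$ be the matrix of a basis of the Sen module of $\rho$. If $\cyc(g)$ is close to $1$, then
\[ g(P)=u(g)P,\qquad u(g)=\rho(g)^{-1}\exp(\Theta\log\cyc(g)). \]
For $g$ as in the statement, $v(u(g)-1)\geq j-O(1)$. By Ax--Sen--Tate, there is a matrix $Q$ over $K_j(\mu_{p^j})$ with $v(P-Q)\geq j-O(1)$. Put $Z=1-PQ^{-1}$, so that $v(Z)\geq j-O(1)$. Then $(g-1)Z=(1-u(g))(1-Z)$. Up to terms of valuation at least $2j-O(1)$, this is $\log\rho(g)-\Theta\log\cyc(g)$.
\end{proof}

\subsection{The reciprocity law}\label{recsec}
For $\xi\in\ii^*$, let $\lambda_\xi$ be the function $\psi\circ\xi\circ\log$ on $I_{j_0}$. We also view it as a function on $\GG^t$ for large $t$.

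\begin{prop}\label{recip}
There is $c_1$ such that, for all $\xi\in\ii^*$, all $L$ and all $b\in L$, we have $\lambda_\xi=\chi_b$ on $\GG^t$ as soon as
\[ t\geq c_1+\max\big(\tfrac12h(\xi),\ \delta_L,\ -v(b-\xi(\Theta))\big). \]
\end{prop}

\begin{proof}
Write $\xi=\xi_0+\xi_1$, where $\xi_0$ vanishes on $[\ii,\ii]$ and $v(\xi_1)\geq-h(\xi)-O(1)$. Extend $\xi_1$ to $\Mat_N(\Qp)$ with the same bound. Let $j$ be an integer exceeding the maximum in the statement by a large constant, and put $M=LK_j(\mu_{p^j})$. Then $\delta_M\leq j+O(1)$.

On $I_M$, the function $\xi_0\circ\log\rho$ is a homomorphism to $\Qp$. By Tate's theorem, its class in $H^1(I_M,\Cp)$ is a multiple of $\log\cyc$. This multiple is $\xi_0(\Theta)$, by functoriality of the Sen operator applied to the associated unipotent representation of dimension $2$.

The function $\xi_1\circ\log\rho$ is a homomorphism modulo $p$ on $I_M$, because $\log\rho$ is one modulo $p^{2j-1}$. By Lemma \ref{period}, it differs from $\xi_1(\Theta)\log\cyc$ by a coboundary and a function with values in $\mathcal O_{\Cp}$.

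Finally, $(\xi(\Theta)-b)\log\cyc$ has values in $\mathcal O_{\Cp}$ on $I_M$. In view of Lemma \ref{etab}, the character $\xi\circ\log\rho-\eta_b$ of $I_M$, taken modulo $p\Zp$, satisfies the hypothesis of Lemma \ref{cobound}. It is therefore trivial on $\GG^t$ for $t>\delta_M+4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
Let $f$ be a matrix entry, viewed as a linear form. Apply Proposition \ref{recip} with $\xi=p^{1-2j}f|_{\ii}$, $L=K_j$ and $b=p^{1-2j}f(\Theta_j)$. For some $t=j+O(1)$, we obtain
\[ f(\log\rho(g))\equiv\eta_{f(\Theta_j)}(g)\pmod{p^{2j}}\qquad(g\in\GG^t). \]
We may assume that $\rho(\GG^t)\subset I_{j+1}$, so that $\log\rho(g)\equiv\rho(g)-1$ modulo $p^{2j}$. Since $t-\delta_{K_j}$ is bounded, the image of $\GG^t$ in $G_{K_j}^{\mathrm{ab}}$ contains $\rec_{K_j}(\exp y)$ when $v(y)\geq c$.
\end{proof}

\subsection{Artin representations}\label{artinsec}
Let $\sigma$ be irreducible with parameter $\xi$. Put $x=\xi(\Theta)$, $h=h(\xi)$ and $m=m(\xi)$. For $s\geq0$, let $E_s\subset K_\infty$ be the fixed field of the stabilizer of $D(x,s)$ in $G_K$. The field $E_s$ decreases as $s$ grows, and it meets $D(x,s+2)$.

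\begin{lemm}\label{Es}
We have $\delta_{E_s}=\max(h-s,0)+O(1)$.
\end{lemm}

\begin{proof}
If $X\in\ii_{j_0}$, then $e^{-\ad X}-1$ is the product of $\ad X$ and an automorphism of $\ii_0$. For $g=\exp X$ this gives
\begin{equation}\label{move}
v(gx-x)=v(\xi\circ\ad X)+O(1).
\end{equation}
So, for $j\geq j_0$, the group $I_j$ stabilizes $D(x,s)$ if $j\geq h-s+O(1)$, and only if $j\geq h-s-O(1)$. Now use \eqref{filt} and Lemma \ref{ram}.
\end{proof}

\begin{lemm}\label{cliff}
If $c_1$ is large enough, the following holds for $s,t\geq h/2+c_1$. We have $\sigma=\Ind_{E_s}^K\sigma_s$, where $\sigma_s$ is an irreducible representation of $\Gal(K_\infty/E_s)$ whose restriction to $\GG^t$ is a sum of characters $\lambda_{g\xi}$ with $g\in G_{E_s}$. If $s'\geq s$, then $\sigma_{s'}$ is induced from $\sigma_s$.
\end{lemm}

\begin{proof}
Put $j=\lceil h/2\rceil+j_0$. By the Campbell--Hausdorff formula, $\lambda_\xi$ is a character of the normal subgroup $I_j$. It occurs in $\sigma$ by Lemma \ref{orbit}. By Clifford theory, $\sigma$ is induced from its $\lambda_\xi$-isotypic part, viewed as a representation of the stabilizer of this character. That stabilizer is $\{g: v(g\xi-\xi)\geq1-j\}$, so it stabilizes $D(x,s)$. We let $\sigma_s$ be the intermediate induction, and we note that $\rho(\GG^t)\subset I_j$.
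\end{proof}

We now fix $c_1\geq2$ for which Proposition \ref{recip} and Lemma \ref{cliff} both hold. Note that $E_s=K$ and $\sigma_s=\sigma$ for large $s$.

\section{Base change and Bushnell--Kutzko elements}

\subsection{Base change of abelian strata}
Types have been followed through tame base change by Bushnell and Henniart (\cite{BH96} and its sequels). We need less precise information, but we need it for wild extensions, and with no loss of level.

\begin{prop}\label{bc}
Let $\sigma$ be an Artin representation of $G_F$, and let $M/F$ be Galois. If $\pi(\sigma)$ contains an abelian stratum $(\beta,r)$ on $V$, then $\pi(\sigma|_{G_M})$ contains the abelian stratum $(\beta,r)$ on $V\otimes_FM$.
\end{prop}

\begin{proof}
The stratum stays abelian because $\delta_M\geq\delta_F$. Since $\Gal(M/F)$ is solvable, we may assume that it has prime order $q$, with generator $\theta$. Put $\pi=\pi(\sigma)$, $\Pi=\pi(\sigma|_{G_M})$, $A_M=A\otimes_FM$ and $r'=r-v(q)$.

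Consider the linear map $f:A_M\times A\to A_M$ given by $f(Z,Y)=(1-\theta)Z+Y$. The identity $qX=\Tr_{M/F}X+\sum_i(1-\theta^i)X$ provides a linear section $S$ of $f$ with $v(SX)\geq v(X)-v(q)$. Thus $\mathfrak a=f(A_M^{r'}\times A^{r'})$ lies between $A_M^r$ and $A_M^{r'}$, and $J=1+\mathfrak a$ is a group.

On $A_M^{r'}\times A^{r'}$, write
\[ (1+Z)(1+Y)\,\theta(1+Z)^{-1}=1+f(Z,Y)+R(Z,Y). \]
The map $R$ vanishes at $0$, and it increases the valuation of differences by at least $r'$. We have $f+R=f\circ(\mathrm{id}+SR)$, and $\mathrm{id}+SR$ is a bijective isometry of $A_M^{r'}\times A^{r'}$. It follows that $(u,y)\mapsto uy\theta(u)^{-1}$ sends the Haar probability measure of $U_M^{r'}\times U^{r'}$ to that of $J$.

The twisted character $\chi_{\Pi,\theta}$ of $\Pi$ is a locally integrable function, invariant under $\theta$-conjugacy. If $y\in\GL(V)$ and $y^q$ is regular, the Shintani identity says that $\chi_{\Pi,\theta}(y)=\chi_\pi(y^q)$, where $\chi_\pi$ is the character of $\pi$ \cite[Ch.~1, \S2 and Th.~6.2]{AC}. The character $\lambda$ of $U_M^{r'}$ attached to $\beta$ is $\theta$-invariant, and $\lambda(y)=\lambda_\beta(y^q)$ for $y\in U^{r'}$. With probability measures, we get
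\[ \int_J\lambda^{-1}\chi_{\Pi,\theta}=\int_{U^{r'}}\lambda_\beta^{-1}(y^q)\chi_\pi(y^q)\,dy=\int_{U^r}\lambda_\beta^{-1}\chi_\pi\neq0 . \]
Hence $\Pi$ contains the restriction of $\lambda$ to $J$, and $J\supset U_M^r$.
\end{proof}

\subsection{Locating $\beta$}\label{locsec}

\begin{prop}\label{local}
Let $\sigma$ be an Artin representation of $G_F$ such that $\pi(\sigma)$ contains a pure abelian stratum $(\beta,r)$. Let $M/F$ be Galois, and let $\BB\subset M$ be a finite $G_F$-stable set whose elements satisfy $v(b)+2r>3-\delta_F$. Let $t\geq r+2\delta_M-\delta_F$. If $\sigma|_{\GG^t}$ is a sum of characters $\chi_b$ with $b\in\BB$, then the eigenvalues of $\beta$ lie in $\DD=\bigcup_{b\in\BB}D(b,t)$.
\end{prop}

\begin{proof}
Each $\chi_b$ is a character of $G_M$. So $\sigma|_{G_M}=\bigoplus_i\chi_{b_i}\otimes\tau_i$, where $b_i\in\BB$ and $\tau_i$ is irreducible and trivial on $\GG^t$. The representation $\Pi=\pi(\sigma|_{G_M})$ is induced from the representation $\bigotimes_i(\chi_{b_i}\circ\det)\,\pi(\tau_i)$ of a parabolic subgroup $P$.

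Put $r'=t-\delta_M\geq r$. By Lemma \ref{depth}(i), there are normed spaces $V_i$ such that $\pi(\tau_i)$ has a nonzero vector $w_i$ fixed by $U^{r'}$. On the orthogonal sum of the $V_i$, let $\mathbf b$ act by $b_i$ on $V_i$. The stratum $(\mathbf b,r')$ is abelian, and $P\cap U^{r'}$ acts on $\bigotimes w_i$ by $\lambda_{\mathbf b}$. So $\Pi$ contains a function supported on $PU^{r'}$ that transforms by $\lambda_{\mathbf b}$.

By Proposition \ref{bc}, $\Pi$ also contains $(\beta,r)$. By Lemma \ref{inter}, some $\beta+T$ is conjugate to some $\mathbf b+T'$, with $v(T)>-r-\delta_M\geq\delta_M-\delta_F-t$ and $v(T')>-t$. The eigenvalues of $\mathbf b+T'$ lie in $\DD$, because $v((\mathbf b-a)^{-1})>t$ for $a\notin\DD$. We conclude by Lemma \ref{spec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
We use the notation of \S\ref{artinsec}. By Lemma \ref{cliff} and Proposition \ref{recip} with $b=0$, the representation $\sigma$ is trivial on $\GG^{m+O(1)}$. By Lemma \ref{depth}, $\pi(\sigma)$ contains a pure abelian stratum $(\beta,r)$ with $r=m/2+c'$, where $c'$ is a large constant.

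Put $M=K_j$ with $j=\lceil m/6\rceil$. Then $\delta_M\leq m/6+O(1)$, and Ax--Sen--Tate gives $b\in M$ with $v(b-x)\geq-5m/6-O(1)$. Let $\BB$ be the $G_K$-orbit of $b$, and let $t=5m/6+c$ with $c$ large. By Proposition \ref{recip}, $\lambda_{g\xi}=\chi_{gb}$ on $\GG^t$ for all $g\in G_K$. We also have $t\geq r+2\delta_M$. Proposition \ref{local} now shows that an eigenvalue of $\beta$ lies in $D(b,t)=D(x,t)$.
\end{proof}

\section{Automorphic induction}

In this section, we carry strata that need not be abelian through automorphic induction, again with no loss of level. The method is Harish-Chandra descent, in the spirit of Howe and Moy \cite{HM}. We combine it with the compatibility of endoscopic transfer and Fourier transform, as is done for instance in \cite{KV}.

\subsection{Separated strata}
Let $V$ be a normed $F$-vector space and $A=\End_F(V)$. We consider two kinds of decomposition $A=B\oplus\bigoplus_\alpha A_\alpha$ into $B$-bimodules.

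\quad(a) The extension $F'/F$ is cyclic of prime degree, $V$ is a normed $F'$-space, and $B=\End_{F'}(V)$. For $\alpha\neq1$ in $\Gal(F'/F)$, the space $A_\alpha$ consists of the $\alpha$-semilinear maps.

\quad(b) We have an orthogonal sum $V=\bigoplus V_i$, and $B=\bigoplus\End_F(V_i)$. The $A_\alpha$ are the spaces $\Hom_F(V_j,V_i)$ with $i\neq j$. In this case we put $F'=F$.

Fix $r\geq4$ and put $\mu=-r-\delta_{F'}$. We write $U_A,\Lambda_A,\NN_A$ for $U^3,\Lambda^r,\NN$, and $U_B,\Lambda_B,\NN_B$ for their analogues in the $F'$-algebra $B$. Thus $\Lambda_B=\{Y\in B: v(Y)>\mu\}$. The projection $P:A\to B$ is orthogonal for the trace pairing, and $A^r\cap B=B^r$. By duality, $P(\Lambda_A)=\Lambda_B$.

Let $w(X)$ be the least valuation of a component of $X\in A$. This is an algebra norm, and
\[ v(X)-(\delta_{F'}-\delta_F)\leq w(X)\leq v(X). \]
Indeed $w=v$ in case (b). In case (a), the $\alpha$-semilinear component of $X$ is $\sum_i\alpha(e_i^*)Xe_i$, with bases of $F'/F$ as in \eqref{dual}. In particular $w>\mu$ on $\Lambda_A$.

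We say that a stratum $(\beta,r)$ with $\beta\in B$ is \emph{separated} if
\begin{equation}\label{sep}
v([\beta,Z])\leq v(Z)+\mu-3\qquad\text{for all $\alpha$ and all $Z\in A_\alpha$.}
\end{equation}
Every element of $\NN_B(\beta)$ then satisfies \eqref{sep}. Moreover, for $Y,Y'\in\NN_B(\beta)$, the map $Z\mapsto YZ-ZY'$ is bijective on each $A_\alpha$. To see this, conjugate $Y$ and $Y'$ into $\beta+\Lambda_B$ by elements of $U_B$; the map then becomes a small perturbation of $\ad\beta$.

\begin{lemm}\label{geom}
Let $(\beta,r)$ be separated.

{\rm (i)} We have $\NN_A(\beta)=\Ad(U_A)\,\NN_B(\beta)$.

{\rm (ii)} If $g\in A^\times$ conjugates an element of $\NN_B(\beta)$ into $\NN_B(\beta)$, then $g\in B^\times$.

{\rm (iii)} The function $Y\mapsto\det_{F'}(\ad Y\,|\,A_\alpha)$ is constant on $\NN_B(\beta)$ modulo $1+p^3\mathcal O_{F'}$.
\end{lemm}

\begin{proof}
Put $B^\perp=\bigoplus A_\alpha$. For $Y\in\Lambda_B$, let $S_Y$ be the inverse of $Z\mapsto\beta Z-Z(\beta+Y)$ on $B^\perp$. It increases $w$ by at least $3-\mu$. For $Z\in B^\perp$, the equation $(\beta+T)(1+Z)=(1+Z)(\beta+Y)$ is equivalent to
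\[ Y=P(W),\qquad Z=-S_Y(W-P(W)),\qquad\text{where }W=T(1+Z). \]
Given $T\in\Lambda_A$, these formulas define a map from $\{Z\in B^\perp: w(Z)\geq3\}$ to itself. Since $(S_Y-S_{Y'})X=S_Y\big((S_{Y'}X)(Y-Y')\big)$, this map increases the $w$-valuation of differences by at least $3$. Its fixed point conjugates $\beta+T$ into $\beta+\Lambda_B$.

Conversely, given $Y\in\Lambda_B$, choose $W\in\Lambda_A$ with $P(W)=Y$. Define $Z$ by the second formula, and put $T=W(1+Z)^{-1}\in\Lambda_A$. This proves (i).

If $Y'g=gY$, the components of $g$ in the $A_\alpha$ vanish by the bijectivity noted above, which gives (ii). For $Y\in\beta+\Lambda_B$, the operator $(\ad\beta)^{-1}\ad Y-1$ on $A_\alpha$ has valuation at least $3$, which gives (iii).
\end{proof}

For $Y$ regular semisimple, with centralizer $T_Y$ and Weyl discriminant $D_A(Y)$, put
\[ I^A(Y,f)=|D_A(Y)|^{1/2}\int_{A^\times/T_Y}f(gYg^{-1})\,dg, \]
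and define $I^B$ in the same way.

\begin{coro}\label{desc}
If $(\beta,r)$ is separated, there is $a>0$ such that $I^A(Y,1_{\NN_A(\beta)})=a\,I^B(Y,1_{\NN_B(\beta)})$ for all $Y\in\NN_B(\beta)$ that are regular in $A$.
\end{coro}

\begin{proof}
By (i) and (ii), the set of $g$ with $gYg^{-1}\in\NN_A(\beta)$ is $U_A\cdot\{g\in B^\times: gYg^{-1}\in\NN_B(\beta)\}$. By (iii), $|D_A/D_B|$ is constant on $\NN_B(\beta)$.
\end{proof}

\subsection{Transfer}
We place ourselves in case (a). Let $\theta$ generate $\Gal(F'/F)$, let $q$ be its order, and let $\kappa$ be a character of $F^\times$ whose kernel is the group of norms from $F'$. It is trivial on $1+p^3\mathcal O_F$, which consists of $q$-th powers.

If $X\in A$ is regular and conjugate to an element of $B$, put
\[ \omega(X)=\kappa\big({\det}_F(y,Xy,X^2y,\dots)\big), \]
where $y$ is a cyclic vector and the determinant is taken in a fixed basis. This does not depend on $y$, and $\omega(gXg^{-1})=\kappa(\det g)\,\omega(X)$. For $Y\in B$, Vandermonde's formula gives
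\begin{equation}\label{vdm}
\omega(Y)=\kappa\Big(e\prod_{0\leq i<j<q}\theta^i\big({\det}_{F'}(\ad Y\,|\,A_{\theta^{j-i}})\big)\Big),
\end{equation}
with a fixed $e\in F'^\times$. The factors are the resultants of the conjugates of the characteristic polynomial of $Y$. Up to a constant, $\omega$ is the transfer factor of \cite{HH} on the group, and that of \cite{Ko} on the Lie algebra.

We say that $f\in C_c^\infty(A)$ \emph{matches} $f'\in C_c^\infty(B)$ if $I^A(Y,\omega f)=I^B(Y,f')$ for all $Y\in B$ that are regular in $A$. Matching on $A^\times$ and $B^\times$ is defined in the same way, with the discriminants of the groups. We use two known results.

\quad(T1) Let $\pi'$ be an irreducible tempered representation of $B^\times$, with automorphic induction $\pi$. There are an isomorphism $\iota$ between $\pi$ and its twist by $\kappa\circ\det$, and a constant $a\neq0$, such that $\tr(\pi(f)\iota)=a\tr\pi'(f')$ whenever $f$ matches $f'$ \cite{HH,HL,HI}.

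\quad(T2) If $f\in C_c^\infty(A)$ matches $f'\in C_c^\infty(B)$, then the Fourier transform of $f$ matches a nonzero multiple of that of $f'$. This is Waldspurger's theorem \cite{Wa}, made unconditional by \cite{Ng}; see \cite[Th.~4.1.3]{KV}. We apply it to $\SL(V)$ and its endoscopic group $B^\times\cap\SL(V)$. The centre of $A$ splits off orthogonally.

\begin{prop}\label{ai}
Let $\sigma'$ be an irreducible Artin representation of $G_{F'}$. If $\pi(\sigma')$ contains a separated stratum $(\beta,r)$, then $\pi(\Ind_{F'}^F\sigma')$ contains $(\beta,r)$, viewed as a stratum over $F$.
\end{prop}

The proof rests on the following computation.

\begin{lemm}\label{transfer}
A nonzero multiple of $1_{\NN_A(\beta)}$ matches a finite sum $1_{\NN_B(\beta)}+\sum_ia_i1_{\NN_B(\beta_i)}$, where $a_i>0$ and the $(\beta_i,r)$ are strata for various $F'$-norms on $V$.
\end{lemm}

\begin{proof}[Proof of Proposition \ref{ai}]
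The Fourier transform of $1_{\NN(\beta)}$, with kernel $\psi_F(-\tr XY)$, is a positive multiple of the density of $\ee(\beta)$ pulled back by $\exp$. By Lemma \ref{transfer} and (T2), we get a matching between these pull-backs.

They are supported on the set of elements whose eigenvalues $y_i$ have valuation at least $4$. The exponential is an equivariant bijection from this set onto its image, and it preserves the absolute values of the discriminants. It also preserves $\omega$, since it multiplies the determinant defining $\omega$ by $\prod_{i<j}(e^{y_i}-e^{y_j})/(y_i-y_j)\in1+p^3\mathcal O_F$. So the matching holds on the groups.

By (T1), $\tr(\pi(\ee(\beta))\iota)$ is a nonzero multiple of a positive combination of the ranks of $\pi'(\ee(\beta))$ and of the $\pi'(\ee(\beta_i))$. The first rank is not zero, so $\pi(\ee(\beta))\neq0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{transfer}]
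By Lemma \ref{geom} and \eqref{vdm}, $\omega$ is constant on the regular elements of $\NN_A(\beta)$. So we only have to express $I^A(Y,1_{\NN_A(\beta)})$ as an orbital integral on $B$.

Let $\Sigma$ be the set of monic polynomials over $F'$ each of whose irreducible factors divides the characteristic polynomial of some element of $\NN_B(\beta)$. By separation, elements of $\tau(\Sigma)$ and $\tau'(\Sigma)$ are coprime when $\tau\neq\tau'$ in $\Gal(F'/F)$.

Let $Y\in B$ be regular in $A$. We say that $Y$ has type $\kk=(k_\tau)$ if its characteristic polynomial over $F'$ is $\prod_\tau\tau(Q_\tau)$, with $Q_\tau\in\Sigma$ of degree $k_\tau$. The $Q_\tau$ are then unique. Let $Y^\natural\in\mm=\prod_\tau\Mat_{k_\tau}(F')\subset B$ have blocks with characteristic polynomials $Q_\tau$. It is $A^\times$-conjugate to $Y$, and any element of $\NN_B(\beta)$ that is $A^\times$-conjugate to $Y$ is $B^\times$-conjugate to $Y^\natural$. By Lemma \ref{geom} and Corollary \ref{desc},
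\[ I^A(Y,1_{\NN_A(\beta)})=a\,I^B(Y^\natural,1_{\NN_B(\beta)}) \]
if $Y$ has a type, and the left side vanishes otherwise.

It thus suffices to find, for each $\kk$, a combination $f_\kk$ of functions $1_{\NN_B(\beta_i)}$, with coefficients $\geq0$, such that $I^B(Y,f_\kk)$ equals $I^B(Y^\natural,1_{\NN_B(\beta)})$ for $Y$ of type $\kk$ and vanishes for the other $Y$. If $\kk$ is concentrated at $\tau=1$, we take $f_\kk=1_{\NN_B(\beta)}$.

In general, parabolic descent writes $I^B(Y^\natural,1_{\NN_B(\beta)})$ as a finite positive combination of integrals $I^{\mm}(Y^\natural,\varphi)$. Each $\varphi$ comes from a flag of $V$ whose graded pieces $\gr_\tau$ have dimensions $k_\tau$. It is obtained by restricting $1_{\NN_B(\beta)}$ to the parabolic subalgebra and integrating along the nilradical. Give each $\gr_\tau$ the subquotient norm. As the flag splits orthogonally, $\varphi$ is invariant under $\Lambda_{\mm}$ and under $\Ad(U_{\mm})$. So $\varphi$ is a positive combination of functions $1_{\NN_{\mm}(X)}$. Every element of such a set $\NN_{\mm}(X)$ is induced by an element of $\NN_B(\beta)$ that preserves the flag.

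Fix one such $X$, induced by $\tilde X$. Twist the $F'$-structure of $\gr_\tau$ so that characteristic polynomials are transformed by $\tau$. Form the orthogonal sum of the twisted spaces, and identify it with $V$ as an $F'$-space. We are now in case (b), over the field $F'$, with the same value of $\mu$.

We claim that $(X,r)$ is separated. A linear map between two distinct twisted summands is an $\alpha$-semilinear map between two graded pieces, with $\alpha\neq1$. These maps form a normed subquotient of $A_\alpha$. The subspaces defining it are stable under $\ad\tilde X$, and hence under its inverse. So \eqref{sep} passes from $\tilde X$ to $X$.

By Lemma \ref{geom} and Corollary \ref{desc} in case (b), $I^B(Y,1_{\NN_B(X)})$ is a fixed positive multiple of $I^{\mm}(Y^\natural,1_{\NN_{\mm}(X)})$ for $Y$ of type $\kk$, and it vanishes for the other $Y$. Summing over the flags and over $X$ gives $f_\kk$.
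\end{proof}

\section{The strata of $\pi(\sigma)$ in the pro-$p$ case}\label{mainsec}

In this section $\Gamma$ is pro-$p$, and we keep the notation of \S\ref{artinsec}. Every subextension of $E_s/K$ is then a tower of cyclic extensions of degree $p$. We first find a stratum of $\pi(\sigma_s)$ by base change, and then we induce it down to $K$. The number of steps is unbounded, which is why Proposition \ref{ai} had to preserve the level.

\begin{lemm}\label{ascent}
There is a constant $c_2$ with the following property. Let $s\geq h/2+c_1$ and $E=E_s$. Suppose that $\pi(\sigma_s)$ contains a pure stratum $(\beta,r)$ over $E$, that the eigenvalues of $\beta$ over $E$ lie in $D(x,s)$, and that $r\leq s-\delta_E-c_2$. Then $\pi(\Ind_E^F\sigma_s)$ contains $(\beta,r)$ for every field $F$ between $K$ and $E$.
\end{lemm}

\begin{proof}
By Proposition \ref{ai}, it is enough to check \eqref{sep} for $K\subset F\subset F'\subset E$ with $F'/F$ cyclic of degree $p$. Choose $b\in E_{s-2}\cap D(x,s)$. Put $\Delta=\delta_{E_{s-2}}-\delta_E$, which is $O(1)$ by Lemma \ref{Es}.

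Write $V\otimes_F\Qpbar=\bigoplus_\tau V_\tau$, where $\tau$ runs through the $F$-embeddings of $E$, each extended to $\Qpbar$. Let $w_E$ be the orthogonal sum of the norms of the spaces $V_\tau=V\otimes_{E,\tau}\Qpbar$. It agrees with $v$ on $V$, and $v\leq w_E\leq v+\delta_E-\delta_F$ on $V\otimes_F\Qpbar$ by Lemma \ref{tensor}. So the operator norms satisfy
\[ v(X)-(\delta_E-\delta_F)\leq w_E(X)\leq v(X)\qquad(X\in\End_F(V)). \]

Lemma \ref{tensor}, applied in $E[\beta]\otimes_EE_{s-2}$, shows that $(\beta-\tau b)^i$ has valuation at least $-is-\Delta$ on $V_\tau$. If $\tau\neq\tau'$, the discs $\tau D(x,s)$ and $\tau'D(x,s)$ are distinct, so $u=\tau b-\tau'b$ satisfies $v(u)<-s$. On $\Hom(V_{\tau'},V_\tau)$ we have $\ad\beta=u+Q$, where
\[ Q(Z)=(\beta-\tau b)Z-Z(\beta-\tau'b),\qquad v(Q^i)\geq-is-2\Delta . \]
Hence $\ad\beta$ has the inverse $\sum_{i\geq0}(-Q)^iu^{-i-1}$ on this space, of valuation at least $s-2\Delta$.

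If $Z$ is $\alpha$-semilinear with $\alpha\neq1$ in $\Gal(F'/F)$, its diagonal blocks vanish. Therefore
\[ v(Z)\geq w_E(Z)\geq w_E([\beta,Z])+s-2\Delta\geq v([\beta,Z])+s-\delta_E+\delta_F-2\Delta . \]
We have $\delta_{F'}\leq\delta_F+1$, by Lemma \ref{ram}(iii) with $y=1$. So \eqref{sep} holds when $c_2\geq2\Delta+4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}]
Put $s=h/2+C$, where $C\geq c_0$ is a large constant. In the first step, the terms $O(1)$ do not depend on $C$. Put $E=E_s$ and $R=s-\delta_E$. By Lemma \ref{Es},
\[ C-O(1)\leq R\leq2C+O(1). \]

\emph{A stratum over $E$.} Choose $a\in E\cap D(x,s+2)$ and $b\in E_{s-c_1-2}\cap D(x,s-c_1)$. Let $M$ be the Galois closure of $E_{s-c_1-2}$ over $E$. Then $\delta_M-\delta_E=O(1)$. By Lemma \ref{cliff} and Proposition \ref{recip}, the restriction of $\tau=\sigma_s\otimes\chi_a^{-1}$ to $\GG^s$ is a sum of characters $\chi_{gb-a}$ with $g\in G_E$.

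Since $v(gb-a)\geq-s-2$, the representation $\tau$ is trivial on $\GG^{s+3}$. By Lemma \ref{depth}, $\pi(\tau)$ contains a pure abelian stratum $(\beta_0,r_1)$ with $r_1=R/2+6$. Apply Proposition \ref{local} over $E$, with $\BB=\{gb-a\}$ and $t=s$. Its hypotheses hold because $v(gb-a)+2r_1\geq10-\delta_E$, and because $R/2\geq6+2(\delta_M-\delta_E)$ for large $C$. We find that the eigenvalues of $\beta_1=a+\beta_0$ lie in $D(x,s)$.

Twisting back by $\chi_a\circ\det$, we see that $\pi(\sigma_s)$ contains the pure stratum $(\beta_1,r_1)$. For large $C$ we have $r_1\leq R-c_2$. By Lemma \ref{ascent}, $\pi(\sigma_{s'})$ contains $(\beta_1,r_1)$ for all $s'\geq s$, and in particular $\pi(\sigma)$ does. An element of $G_K$ that fixes a point of $D(x,s)$ fixes $E$. So $K[\beta_1]=E[\beta_1]$, and the stratum is pure over $K$.

\emph{Proof of} (i). Let $\beta$ be pure for a norm $v'$ on $K^n$, and embed $K[\beta]$ so that $\beta\in D(x,h/2+c_0)$. Then $K[\beta]\supset E$, so $K^n$ is a normed $E$-space of dimension $\dim\sigma_s$. Identify it with the space of $\beta_1$ in such a way that the unit balls correspond. The two operator norms then differ by at most $1$. Both $\beta-a$ and $\beta_1-a$ have valuation at least $-s-2$ for their own norms, so $v'(\beta-\beta_1)\geq-s-3$.

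Put $s'=s+c_2+4$ and $r=s+4-\delta_{E_{s'}}$. We have $r\geq R+4\geq r_1+1$. By Lemma \ref{mono} over $E_{s'}$, the representation $\pi(\sigma_{s'})$ contains $(\beta,r)$ for the norm $v'$. Since $r=s'-\delta_{E_{s'}}-c_2$, Lemma \ref{ascent} shows that $\pi(\sigma)$ contains $(\beta,r)$. By Lemma \ref{Es}, $r$ is bounded in terms of $\rho$ and $C$. By Lemma \ref{mono}, we may replace $r$ by this bound.

For the existence, put $s_0=h/2+c_1$. The degree of $E_{s_0}/K$ divides $n$ by Lemma \ref{cliff}. If $c_0\geq c_1+2$, we can take any $\beta\in E_{s_0}\cap D(x,s_0+2)$, acting by scalars on a normed $E_{s_0}$-space.

\emph{Proof of} (ii). Fix $C$ depending only on $\rho$. Since $r_1$ is bounded, we may assume that $r\geq r_1$. Put $t=\max(r,(h+r)/2)+c$, with $c$ large. Choose $b'\in E_{t-2}\cap D(x,t)$, and let $M'$ be the Galois closure of $E_{t-2}$ over $K$. By Lemma \ref{Es}, $\delta_{M'}\leq\max(h-t,0)+O(1)$. So we have $t\geq r+\delta_{M'}$, and also $t\geq s$.

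By Lemma \ref{inter}, some $\beta+T$ is conjugate to some $\beta_1+T_1$, where $T$ and $T_1$ have valuation greater than $-r-\delta_K\geq\delta_{M'}-\delta_K-t$. Let $\DD$ be the union of the conjugates of $D(b',t)=D(x,t)$. By Lemma \ref{spec} for $\beta_1$, the eigenvalues of $\beta_1+T_1$ lie in $\DD$. By the same lemma for $\beta$, those of $\beta$ lie in $\DD$.
\end{proof}

\section{Root numbers}\label{rootsec}

We now prove Theorem \ref{thD}, with no pro-$p$ hypothesis. The Lie algebra of $\Gamma$ is perfect. Hence $I$ is open, $h=m+O(1)$, and every open subgroup of $\Gamma$ has finite abelianization. Since $\sigma$ is trivial on $I_{m+O(1)}$, only finitely many $\sigma$ have bounded $m$, and we may assume that $m$ is large. We write $\sim$ for equality up to a root of unity of bounded order, and we show that $W(\sigma)\sim1$.

Put $s=h/2+c_1$, $E=E_s$ and $k=\dim\sigma_s$. Choose $s'\in s+\mathbf N$ with $m-C-1<s'\leq m-C$, where $C$ is a large constant. For $t=s,s+1,\dots,s'$, choose $b_t\in E_t\cap D(x,t+2)$. Put
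\[ b=b_s,\qquad a=b_{s'},\qquad F=E_{s'},\qquad f(z)=z-z\log(z/a). \]
By Lemma \ref{Es}, $\delta_{E_t}=m-t+O(1)$. In particular $\delta_F$ is bounded, so $F$ belongs to a finite set of subfields of $K_\infty$.

\begin{lemm}
We have $W(\sigma)\sim\psi_E(f(b))^k$.
\end{lemm}

\begin{proof}
Langlands constants are fourth roots of unity, so $W(\sigma)\sim W(\sigma_s)$. We measure depths with $v$. By Proposition \ref{recip} and Lemma \ref{cliff}, $\tau=\sigma_s\otimes\chi_b^{-1}$ has bounded depth, whereas $\chi_b$ has depth $m/2+O(1)$.

We use a theorem of Deligne and Henniart \cite[Th.~4.6]{DH}: if a virtual representation $\nu$ has dimension $0$, trivial determinant, and depth less than half that of a character $\chi$, then $W(\nu\otimes\chi)=1$. Taking $\nu=\tau-\det\tau-(k-1)$ gives
\[ W(\sigma_s)=W(\chi_b\det\tau)\,W(\chi_b)^{k-1}. \]

Let $\chi$ be either of these two characters. Up to a positive factor, $W(\chi)$ is the integral of $\chi^{-1}\psi_E$ over $b\mathcal O_E^\times$. By stationary phase, we may restrict to the elements $b(1+y)$ with $v(y)\geq c$, for a fixed large $c$. There the integrand is $\chi(b)^{-1}\psi_E(b)\psi_E(b(y-\log(1+y)))$. An isometric change of variable turns $y-\log(1+y)$ into $z^2/2$. So $W(\chi)$ is the product of $\chi(b)^{-1}\psi_E(b)$ and a Weil index, which is an eighth root of unity. Hence
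\[ W(\sigma)\sim\det\sigma_s(b)^{-1}\psi_E(b)^k. \]

For large $C$, the character $\det\tau$ is trivial at $b/a$, so $\det\sigma_s(b/a)=\psi_E(b\log(b/a))^k$. Finally, $\det\sigma_s(a)=\pm\det\sigma_{s'}(a)$, and this is $\sim1$ because $\Gal(K_\infty/F)$ has finite abelianization.
\end{proof}

The next lemma completes the proof of Theorem \ref{thD}.

\begin{lemm}
We have $v(\Tr_{E/F}f(b))\geq-O(1)$.
\end{lemm}

\begin{proof}
We first show that $v([E:E_t])\geq2(t-s)-O(1)$. By \eqref{move}, there is $j=m-t+O(1)$ such that the normal pro-$p$ subgroup $I_j$ fixes $E_t$. The index of the subgroup of $I_j$ fixing $E$ divides $[E:E_t]$. If $\exp X$ fixes $E$, then $v(\xi\circ\ad X)\geq-s-O(1)$. The form $\xi([X,Y])$ on $\ii_0$ is alternating, so it has two elementary divisors of valuation $-h$. The index is therefore at least $p^{2(h-s-j)-O(1)}=p^{2(t-s)-O(1)}$.

Now write $f(b)=a+\sum_{t<s'}y_t$, with $y_t=f(b_t)-f(b_{t+1})\in E_t$. The function $f$ does not increase distances on $a(1+p^2\mathcal O_{\Cp})$, so $v(y_t)\geq-t-3$. By Lemma \ref{ram}(iii),
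\[ v(\Tr_{E/F}y_t)\geq v([E:E_t])+v(y_t)+\delta_{E_t}-\delta_F\geq m-2s-O(1). \]
Likewise $v(\Tr_{E/F}a)=v([E:F])-m\geq m-2s-O(1)$. Since $2s=m+O(1)$, the lemma follows.
\end{proof}

\end{document}
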